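\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Khr}{\overline{\mathit{Kh}}}
\newcommand{\BN}{\overline{\mathit{BN}}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sq}{\mathit{Sq}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}

\title{The breadth of Khovanov homology detects the figure-eight knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a knot whose reduced Khovanov homology over $\Z/2\Z$ lies in five consecutive homological gradings, or in five consecutive even quantum gradings, is the unknot, a trefoil, or the figure-eight. Nothing is assumed about dimension or thinness. We also determine the groups which fit in six consecutive homological gradings. The main tool is an action of the subalgebra $\mathcal{A}(1)$ of the Steenrod algebra.
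\end{abstract}

\maketitle

The list of knots known to be determined by their Khovanov homology is short. Kronheimer and Mrowka placed the unknot on it \cite{KM}, and Baldwin and Sivek the trefoils \cite{BStrefoil}. Baldwin, Dowlin, Levine, Lidman, and Sazdanovic added the figure-eight, by showing that it is the only knot whose reduced Khovanov homology over $\Q$ has dimension 5 and lies in $\delta$-grading zero \cite[Theorem 1]{BDLLS}. The cinquefoils were added by Baldwin--Hu--Sivek \cite{BHS} (see also Farber--Reinoso--Wang \cite{FRW}), and $5_2$ by Baldwin--Sivek \cite{BSnonfibered}. Each of these theorems takes the dimension of the homology as part of its input. More recently, Cheng characterized the unknot in terms of gradings alone, as the only knot whose reduced homology over $\Z/2\Z$ lies in one quantum grading modulo four \cite{Cheng}.

Here we show that the figure-eight can also be recognized just from the gradings in which its homology is nonzero. Write $\F=\Z/2\Z$, and let $\Khr(K)$ be reduced Khovanov homology over $\F$. We denote the homological grading by $i$ and half of the quantum grading by $j=q/2$, so that $\delta=j-i$ and the Jones polynomial is
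\[V(t)=\sum_{i,j}(-1)^i t^j\dim\Khr^{i,j}(K).\]
The \emph{homological breadth} of $\Khr(K)$ is the difference between the largest and smallest values of $i$ on its support. The \emph{quantum breadth} is defined in the same way using $j$. Both are equal to 4 for the figure-eight.

\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot.
\begin{enumerate}
\item If either the homological or the quantum breadth of $\Khr(K)$ is at most $4$, then $K$ is the unknot, a trefoil, or the figure-eight knot.
\item If the homological breadth of $\Khr(K)$ is $5$, then, up to mirroring, $K$ is $T(2,5)$, or $5_2$, or a fibered knot of genus $3$ with the same bigraded $\Khr$ and the same Alexander polynomial as $T(3,4)$.
\end{enumerate}
\end{theorem}

The bound in (1) is sharp, as both breadths are 5 for each of the three knots named in (2). The theorem has two limitations. We do not prove that the last knot in (2) is $T(3,4)$ itself, and our method needs characteristic 2, whereas \cite{BDLLS} works over $\Q$. The following is immediate from (1).

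\begin{corollary}
If $K$ is nontrivial and $\Khr(K)$ vanishes for $|i|>2$, or vanishes for $|q|>4$, then $K$ is the figure-eight knot.
\end{corollary}

The difficulty is to bound the dimension, after which the detection results above apply. For this we need more structure on $\Khr(K)$. Let $\BN(K)$ be reduced Bar-Natan homology over $\F[h]$ \cite{BN}, where $h$ lowers $j$ by one. Its chain complex is homotopy equivalent to the direct sum of one copy of $\F[h]$ with $i=0$ and some complexes $h^r\colon\F[h]\to\F[h]$ with $r\geq1$. Thus $\Khr(K)$ has a homogeneous basis consisting of one \emph{unpaired} element, with $i=0$, and \emph{pairs} $x\to x'$ whose $(i,j)$-gradings differ by $(1,r)$. We call $r$ the \emph{length} of the pair. The first Bar-Natan differential $b$ takes $x$ to $x'$ for each pair of length one, and kills all other basis elements.

\begin{proposition}\label{prop:structure}
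For every knot $K$, the following hold.
\begin{enumerate}
\item[(a)] There are operators $f$ and $d$ on $\Khr(K)$, of $(i,j)$-degrees $(2,2)$ and $(3,3)$, such that $d$ commutes with $b$ and $f$, and
\[d=bf+fb,\qquad f^2=bd.\]
\item[(b)] There is a spectral sequence from $\Khr(K)$ to a $1$-dimensional vector space, with differentials $d_{2r+1}$ of degree $(2r+1,3r)$ for $r\geq1$, in which $d_3=d$.
\item[(c)] There is a spectral sequence of $\F[h]$-modules starting from $\BN(K)$, with differentials of the same degrees, whose limit vanishes for odd $i$. In it,
\[h\,d_3=0,\qquad h^3d_5=0.\]
\end{enumerate}
\end{proposition}

The spectral sequences come from Ballinger's work \cite{Ballinger}. We use Cheng's model for them \cite[Section 3]{Cheng}, and Cheng proved a version of $hd_3=0$ modulo $h^2$ by a different method. Our observation is that this model is a module over the Steenrod algebra, on which the differential is $Q_1+hQ_0$. Part (a) says that $b$ and $f$ satisfy the relations of $\Sq^1$ and $\Sq^2$. These operators change the quantum grading, unlike the Steenrod squares of Lipshitz and Sarkar \cite{LS}. The relation $f^2=bd$ was suggested by the formula for the square of the conjugation on knot Floer homology \cite{HM,Zemke}, and the proof of (c) imitates the classical use of Adams operations to bound Atiyah--Hirzebruch differentials. Everything is constructed from a diagram, and no invariance statement is needed.

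We first deduce the theorem, and then prove the proposition. We will use the following standard facts \cite{Jones,LM,Murakami}, in which $\zeta=e^{\pi\sqrt{-1}/3}$:
\begin{gather}
V(1)=1,\quad V'(1)=0,\quad V''(1)=-3\Delta_K''(1),\quad V(\sqrt{-1})=\pm1,\label{eqn:jones}\\
|V(\zeta)|^2\text{ is a power of $3$ which divides }V(-1).\label{eqn:zeta}
\end{gather}
Indeed, $|V(\zeta)|^2$ and $|V(-1)|$ are the orders of the first homology of the branched double cover over $\Z/3\Z$ and over $\Z$, respectively. Knot Floer homology enters through the next lemma, which follows the case analysis in \cite{BDLLS}.

\begin{lemma}\label{lem:floer}
If $\dim\Khr(K)\leq3$, then $K$ is the unknot or a trefoil. If $\dim\Khr(K)=5$ and $K$ is not the figure-eight, then some $\delta$-grading of $\Khr(K)$ has dimension at least $4$, the knot $K$ is fibered of genus $g\geq2$, and
\[\Delta_K(t)=1\pm(t^g-t^{g-1}-t^{1-g}+t^{-g}).\]
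\end{lemma}

\begin{proof}
By Dowlin's spectral sequence \cite{Dowlin} and universal coefficients, we have $\dim\HFK(K;\Q)\leq\dim\Khr(K)$. If equality holds, then the $\delta$-graded dimensions agree up to a shift and a reflection. The only knots with $\dim\HFK(K;\Q)\leq3$ are the unknot and the trefoils \cite{OS,HW}. This gives the first claim, and shows that $\dim\HFK(K;\Q)=5$ in the second.

Wang \cite[Theorem 1.1]{Wang} proved that, over any field and for every $m$,
\[\dim\HFK_{m-1}(K,g-1)\geq\dim\HFK_m(K,g).\]
So the top group is $1$-dimensional and $K$ is fibered \cite{Ghiggini,Ni}. Since $K$ is not a trefoil or the figure-eight, $g\geq2$. There is then one generator in each of the Alexander gradings $\pm g$, $\pm(g-1)$, and $0$. The top two have Maslov gradings $m$ and $m-1$, and the lemma follows from the symmetry of $\HFK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
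Let $H=\Khr(K)$. By Lemma~\ref{lem:floer}, we may assume that $\dim H>3$. Grade $H$ by whichever of $i$ and $j$ appears in the hypothesis, shifted so that
\[H=H_0\oplus\dots\oplus H_5,\]
with $H_0=0$ in part (1), and with $H_0$ and $H_5$ nonzero in part (2). The operators $b,f,d$ have degrees $1,2,3$. Apart from $d$, the only possible differential in Proposition~\ref{prop:structure}(b) is $d_5$, from degree $0$ to degree $5$ in part (2).

Let $e$ be the degree of the class which survives this spectral sequence. Its homological grading is even, since $V(1)=1$. Mirroring $K$ dualizes $H$ and its pairs, and the structures in (a) and (b) can be dualized along with them. We may therefore assume that $e\geq3$. Then $d$ is injective on $H_1$ and $H_2$, and
\begin{equation}\label{eqn:dim}
\dim H=2\dim(H_0\oplus H_1\oplus H_2)+1.
\end{equation}
Moreover, for $k=3,4$, the quotient $H_k/dH_{k-3}$ has dimension one if $k=e$, and is zero otherwise.

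The key point is that $f$ induces an injection $H_1\to H_3/dH_0$. Indeed, suppose that $fy=dx$ with $y\in H_1$ and $x\in H_0$. Then $d(by)=f^2y=d(fx)$, so $by=fx$. It follows that
\[dy=bfy+fby=bdx+f^2x=0,\]
and hence $y=0$. Thus either $H_1=0$, or else
\begin{equation}\label{eqn:shape}
\begin{gathered}
e=3,\qquad H_1=\langle y\rangle,\qquad H_3=dH_0\oplus\langle fy\rangle,\qquad H_4=\langle dy\rangle,\\
H_2=\langle by\rangle+fH_0.
\end{gathered}
\end{equation}
The second line follows from the first: for $z\in H_2$, the element $dz=b(fz)+f(bz)$ lies in $\langle bdy\rangle+fdH_0=d(\langle by\rangle+fH_0)$.

We begin with part (1), where $H_0=0$. Suppose $H_1=0$. Then $\dim(H_3\oplus H_4)\leq1$, and $z\mapsto(bz,fz)$ is injective on $H_2$ because $d$ is. This gives $\dim H\leq3$, contrary to our assumption. So \eqref{eqn:shape} holds, and by \eqref{eqn:dim} the elements
\[y,\quad by,\quad fy,\quad dy,\quad bdy\]
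form a basis of $H$. They lie in a single $\delta$-grading. The unpaired one is $fy$, so it has $i=0$, and it has $j=0$ because $V'(1)=0$. Since $|V(-1)|=5$, the reduced homology over $\Q$ is also $5$-dimensional and lies in $\delta$-grading zero. Therefore $K$ is the figure-eight, by \cite[Theorem 1]{BDLLS}.

We turn to part (2), and first claim that every pair has length $r\leq4$. A pair of length $r$ gives a summand $\F[h]/(h^r)$ of $\BN(K)$ in some homological grading $i$, and such a summand for the mirror in grading $1-i$. It therefore suffices to show that $h^4$ kills the part $P$ of the Bar-Natan homology of either knot in any one odd grading. In Proposition~\ref{prop:structure}(c), only $d_3$ and $d_5$ can be nonzero, and nothing in $P$ survives. If $P$ is in one of the top three gradings, then no differential leaves it, so $P/\operatorname{im}d_3$ is the image of $d_5$. Hence $h^3P\subset\operatorname{im}d_3$ and $h^4P=0$. If $P$ is in one of the bottom three, then no differential enters it, so $d_5$ is injective on $P\cap\ker d_3$. This submodule contains $hP$, and again $h^4P=0$.

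Suppose now that $H_1=0$. Then $H_0$ is spanned by the unpaired element $x$, so $e$ is even, and $e=4$. Thus $H_3=\langle dx\rangle$ and $\dim H_4=1$. Every basis element of $H_2$ is paired with one of $H_3$, and $H_2\neq0$ by \eqref{eqn:dim}. So $\dim H=5$ and $dx=bfx\neq0$. The groups $H_0,H_2,H_3,H_5$ are then spanned by $x,fx,dx,dfx$, and $H_4$ and $H_5$ form a pair, of length $r$ say. Using $V'(1)=0$ to fix the quantum shift, we obtain
\[V(t)=t^{r+1}(1+t^2)(1-t^3)+t^6,\qquad V(\zeta)=2\zeta^{r+2}+1.\]
If $r=3$ then $|V(\zeta)|^2=7$. If $r=4$ then $|V(\zeta)|^2=9$ and $V(-1)=-3$. Both contradict \eqref{eqn:zeta}. If $r=1$, then $H\cong\Khr(T(2,5))$ as bigraded vector spaces, so $K=T(2,5)$ by \cite{BHS}. If $r=2$, then the generators of $H$ lie at
\[(i,j)=(0,3),\ (2,5),\ (3,6),\ (4,6),\ (5,8),\]
as for $T(3,4)$. In this case $\Delta_K''(1)=10$ by \eqref{eqn:jones}, while Lemma~\ref{lem:floer} says that $K$ is fibered with $\Delta_K''(1)=\pm2(2g-1)$. Hence $g=3$ and $\Delta_K=\Delta_{T(3,4)}$.

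Suppose instead that \eqref{eqn:shape} holds. The unpaired element then has odd degree. So $H_0$ is spanned by one element $x$, which forms a pair $x\to y$ of some length $r$. In particular $by=0$, which gives $H_2=\langle fx\rangle$ and $dy=bfy$. As $H_4$ is in the image of $b$, the group $H_5$ is spanned by the unpaired element. There are two cases.

If $fx\neq0$, then $fdx=dfx\neq0$, so $x,fx,dx,dfx,y,fy,dy$ form a basis of $H$. As before, we compute that
\[V(t)=t^{-r}(1+t^{-2})(1-t^{-3})+t^{-5}+t^{-3}-t^{-2}.\]
For $r=2,3,4$ this gives $|V(\zeta)|^2=7,13,13$, so $r=1$. Then $H$ lies in one $\delta$-grading and has the bigraded dimensions of $\Khr(5_2)$, up to mirroring. The same is therefore true over $\Q$, and $K$ is $5_2$ or its mirror by \cite[Theorem 1.6]{BSnonfibered}.

If $fx=0$, then $\dim H=5$. We have $r\geq2$, since otherwise $f^2x=dbx=dy\neq0$. Hence $bx=0$ and $dx=0$, so $d_5$ takes $x$ to the generator of $H_5$. This gives
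\[V(t)=t^{1-r}(1-t^{-6})+t^{-5}+t^{-3}-t^{-2},\]
and the condition $V(\sqrt{-1})=\pm1$ forces $r=3$. But then $H$ has dimensions $3,1,1$ in three different $\delta$-gradings, contradicting Lemma~\ref{lem:floer}.
\end{proof}

It remains to prove Proposition~\ref{prop:structure}. Fix a based diagram of $K$ with $n>0$ crossings. Let $A$ be its interlacement matrix over $\F$, so that $A_{kl}=1$ exactly when the crossings $k\neq l$ alternate along the knot. This matrix is symmetric, and $A\one=0$ for $\one=(1,\dots,1)$. Let $\nu_k$ be $0$ at a positive crossing and $1$ at a negative one. For a resolution $\sigma\in\{0,1\}^n$, put
\[i(\sigma)=|\sigma|-|\nu|,\qquad T_\sigma=A+\operatorname{diag}(\sigma+\nu),\qquad Z_\sigma=\ker T_\sigma\subset\F^n.\]
Label the circles of $\sigma$ by elements of $\F$, with $0$ on the based circle, and let $y_k$ be the sum of the labels of the two arcs at crossing $k$. The map sending a labeling to $y$ is an isomorphism onto $Z_\sigma$ \cite[Section 3.3]{Cheng}.

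Consider the resolution whose circles bound the black regions of a checkerboard coloring, and write its matrix as $A+S$, with $S=\operatorname{diag}(s_k)$ and $s_k\in\{0,1\}$. The resolution bounding the white regions has matrix $A+S+I$. There are $n+2$ regions, so the nullities of these matrices add up to $n$. Hence $A+S$ is idempotent, that is,
\begin{equation}\label{eqn:planar}
A^2+AS+SA=A.
\end{equation}

We next recall some facts about the mod 2 Steenrod algebra \cite{Milnor}. Let $Q_0,Q_1,Q_2$ be the Milnor primitives, of degrees $1,3,7$. They are commuting derivations of square zero. Let $G=\Sq(0,2)$, which has degree $6$ and coproduct $G\otimes1+Q_1\otimes Q_1+1\otimes G$. Then $\Sq^2\Sq^2=Q_0Q_1$, and
\begin{equation}\label{eqn:milnor}
\begin{aligned}
{}[\Sq^2,Q_0]&=Q_1,&\quad[\Sq^4,Q_0]&=Q_1\Sq^2,&\quad[G,Q_0]&=Q_2,\\
[\Sq^2,Q_1]&=0,&[\Sq^4,Q_1]&=Q_2,&[G,Q_1]&=0.
\end{aligned}
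\end{equation}
For a graded module $M$ over the Steenrod algebra, we give $h$ degree $2$ and equip $M[h]$ with the degree 3 differential
\[\cD=Q_1+hQ_0.\]
On the Thom class $U_\xi$ of a virtual bundle, $Q_0$ and $Q_1$ act as multiplication by the first and third power sums of the Stiefel--Whitney roots of $\xi$.

Identify $\F[c]=\F[c_1,\dots,c_n]$ with the cohomology of $(\mathbb{RP}^\infty)^n$, and set $x_k=c_k^2$. We view a class $\ell$ of degree one as a linear form on $\F^n$, and let $L(\ell)$ be the line bundle with $w_1=\ell$. To $\xi=\sum m_\ell L(\ell)$ we associate a bilinear form and an integer-valued function on $\F^n$,
\[T^\xi=\sum m_\ell\,\ell\otimes\ell,\qquad N^\xi(p)=\sum_{\ell(p)=1}m_\ell.\]
With this notation,
\begin{equation}\label{eqn:thom}
\cD U_\xi=\sum_k c_k\Big(hT^\xi_{kk}+\sum_lT^\xi_{kl}x_l\Big)U_\xi.
\end{equation}
Now let $\theta_k=\sum_lA_{kl}c_l$, and define
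\[\xi_\sigma=\sum_k\Big((\sigma_k-\nu_k)L(c_k)+(-1)^{\nu_k}L(\theta_k)+s_k\big(L(c_k)+L(\theta_k)-L(c_k+\theta_k)\big)\Big).\]
This bundle is chosen so that
\begin{equation}\label{eqn:bundle}
T^{\xi_\sigma}=T_\sigma,\qquad N^{\xi_\sigma}\text{ is constant on }\one+Z_\sigma.
\end{equation}
The first assertion is \eqref{eqn:planar}. For the second, take $p=\one+y$ with $y\in Z_\sigma$. Then $c_k(p)=1+y_k$ and $\theta_k(p)=(\sigma_k+\nu_k)y_k$, so the $k$th summand contributes $\sigma_k-\nu_k$ to $N^{\xi_\sigma}(p)$ for either value of $y_k$.

To assemble the resolutions, let $E_k$ be the universal plane bundles over $BO(2)^n$, with $w_1(E_k)=c_k$ and $w_2(E_k)=a_k$. Let $U$ be the Thom class of $\xi_{(0,\dots,0)}+\sum_k(E_k-L(c_k))$, placed in degree $-2n$. Since $\Sq(a_k)=a_k(1+c_k+a_k)$, the quotient
\[M=\F[c,a]/(a_1^2,\dots,a_n^2)\cdot U\]
is a module over the Steenrod algebra. It is filtered by submodules if we give $\F[c]a^\sigma U$ the \emph{height} $i(\sigma)$. The associated graded module is $\bigoplus_\sigma M_\sigma$, where $M_\sigma$ is the Thom module $\F[c]U_{\xi_\sigma}$ with its generator in degree $2|\sigma|-2n$. The third power sum of $E_k$ is $c_k^3+c_ka_k$. Hence $\cD$ is the sum of the differentials of the $M_\sigma[h]$ and multiplication by $\sum_kc_ka_k$. By \eqref{eqn:thom}, this is Cheng's complex, except that he sets $h^2=0$. The quantum grading is
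\begin{equation}\label{eqn:q}
2j=q=3i-\deg.
\end{equation}
The first part of the next lemma is \cite[Lemma 3.1 and Proposition 3.2]{Cheng} over $\F[h]$. We give a proof in a form that we can reuse.

\begin{lemma}\label{lem:model}
The $E_1$ page of the height filtration on $(M[h],\cD)$ is the reduced Bar-Natan complex. The homology of $(M[h],\cD)$ lies in even degrees, and that of $(M,Q_1)$ is $1$-dimensional.
\end{lemma}

\begin{proof}
Fix $\sigma$. Choose a projection $\pi\colon\F^n\to\F^n$ with kernel $Z_\sigma$, and write $\xi_\sigma=\xi'+\xi''$ with $\xi'=\pi^*\xi_\sigma$. Then $T^{\xi''}=0$, so the Thom class $U''$ of $\xi''$, which we place in degree zero, is killed by $Q_0$ and $Q_1$. Let $c'$ be a basis of the linear forms vanishing on $Z_\sigma$, and complete it to a basis $(c',c'')$. As a complex,
\begin{equation}\label{eqn:split}
M_\sigma[h]=\F[c'',h]U''\otimes_{\F[h]}\F[c',h]U_{\xi'}.
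\end{equation}
The first factor has homology $\F[x'',h]/((x''_k)^2+hx''_k)$. View the second as an exterior algebra over $\F[x',h]$, using the square-free monomials in $c'$. The form $T_\sigma$ is nondegenerate on $\F^n/Z_\sigma$. So by \eqref{eqn:thom}, the part of $\cD$ which raises exterior degree is the Koszul differential of a regular sequence with quotient $\F[h]$. The rest of $\cD$ lowers exterior degree, and the resulting spectral sequence collapses by parity. The second factor therefore has homology $\F[h]$, generated by a class $v'$ lying $\operatorname{rank}T_\sigma$ degrees above the Thom class.

Put $v_\sigma=U''v'$ and $y_k=x_k+h$. The commutators of $\cD$ with $\partial/\partial c_k$ and with $c_k$ are $(T_\sigma y)_k$ and $y_k^2+hy_k$. Comparing ranks over $\F[h]$, we find that
\[H(M_\sigma[h])=R_\sigma v_\sigma,\qquad R_\sigma=\F[y,h]/\big((T_\sigma y)_k,\ y_k^2+hy_k\big).\]
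The ring $R_\sigma$ has one variable $X$, with $X^2=hX$, for each unbased circle. Also, \eqref{eqn:q} gives $v_\sigma$ the usual quantum grading $\dim Z_\sigma+|\sigma|+n-3|\nu|$.

If $\sigma$ and $\sigma'$ differ only at $k$, then multiplication by $c_k$ is an $\F[x,h]$-linear chain map between their complexes in both directions. Suppose that $\sigma'$ merges two circles of $\sigma$, with labels $X_1$ and $X_2$. For degree reasons, $c_kv_\sigma$ is $v_{\sigma'}$ or zero. It is not zero, because $c_k^2v_\sigma=(X_1+X_2+h)v_\sigma\neq0$. The two maps are thus determined by $v_\sigma\mapsto v_{\sigma'}$ and $v_{\sigma'}\mapsto(X_1+X_2+h)v_\sigma$, which are Bar-Natan's merge and split.

For the last statement, filter by $\deg-3i$ instead. The leading differential is now the Koszul differential $\sum c_ka_k$. Its homology is $\F[h]a_1\cdots a_nU$, or $\F a_1\cdots a_nU$ when $h=0$.
\end{proof}

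The height filtrations on $M$ and $M[h]$ thus give spectral sequences with $E_2$ pages $\Khr(K)$ and $\BN(K)$. By \eqref{eqn:q}, the differential $d_m$ raises $q$ by $3m-3$. On the $E_1$ page $q$ is even, so only odd $m$ occur, and $\deg\equiv i$ modulo 2. These are the spectral sequences of (b) and (c).

To control their differentials, let $\rho(h^sm)=s-\deg m$ for homogeneous $m\in M$. We regard $\rho$ and $\binom{\rho}{2}$, reduced modulo 2, as diagonal operators, and set
\[\Phi=\Sq^2+h\rho,\qquad\Theta=G+h\Sq^4+h^2\Sq^2\rho+h^3\binom{\rho}{2}.\]
These formulas make sense for any graded module over the Steenrod algebra. The operator $hQ_0$ preserves $\rho$, while $Q_1$ raises it by one modulo 4. So $[\rho,\cD]=Q_1$ and $[\binom{\rho}{2},\cD]=Q_1\rho$. Together with \eqref{eqn:milnor}, this gives $[\Phi,\cD]=0$ and
\[[\Theta,\cD]=hQ_2+h(Q_2+hQ_1\Sq^2)+h^2(hQ_1\rho+\Sq^2Q_1)+h^3Q_1\rho=0.\]
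Thus $\Phi$ and $\Theta$ are filtered $\F$-linear chain maps. Say that a class $z$ has \emph{weight} $w\in\Z/4\Z$ if $\Phi z=whz$ and $\Theta z=\binom{w}{2}h^3z$.

\begin{lemma}\label{lem:weight}
There is a constant $w_0$ such that every class of grading $j$ on the $E_1$ page of $M[h]$ has weight $w_0-j$.
\end{lemma}

\begin{proof}
If $u$ is killed by $Q_0$ and $Q_1$, and hence by $\Sq^3$, then the Cartan formula gives
\begin{equation}\label{eqn:leibniz}
\Phi(uz)=(\Phi u)z+u\Phi z,\qquad\Theta(uz)=(\Theta u)z+h(\Phi u)(\Phi z)+u\Theta z.
\end{equation}
We have $\Phi h=h^2$ and $\Theta h=0$, while $\Phi x_k=x_k^2$ and $\Theta x_k=x_k^4+h^3x_k$. Since $x_k^2=hx_k$ in $R_\sigma$, multiplication by $h$ or $x_k$ raises weight by one.

We claim that $v_\sigma=U''v'$ has a weight. The class $v'$ has one, because the homology of the second factor in \eqref{eqn:split} is $\F[h]v'$, and $(w,\binom w2)$ takes all four values modulo 2. Write $\Phi U''=\alpha U''$ and $\Theta U''=\alpha'U''$. Then $\alpha$ and $\alpha'$ are cycles in $\F[c,h]$, and by \eqref{eqn:leibniz} it is enough to show that they act as zero on $R_\sigma v_\sigma$.

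Each of them acts as an element of $R_\sigma$. This ring embeds in a product of copies of $\F[h]$ by the evaluations $x=hp$, for $p\in\one+Z_\sigma$. So it suffices to show that the squares of $\alpha$ and $\alpha'$, which are polynomials in $x$ and $h$, vanish at these points. Now $\alpha$ and $\alpha'$ are $\F[h]$-combinations of products of positive-degree Stiefel--Whitney classes of $\xi''$, and the square of the total class $w(\xi'')$ evaluates at $x=hp$ to the series $(1+h)^{N^{\xi''}(p)}$. Since $\pi p$ also lies in $\one+Z_\sigma$, we have $N^{\xi''}(p)=N^{\xi_\sigma}(p)-N^{\xi_\sigma}(\pi p)=0$ by \eqref{eqn:bundle}. This proves the claim.

It follows that the part of $R_\sigma v_\sigma$ in grading $j$ has weight $w_\sigma-j$ for some $w_\sigma$. The edge maps are nonzero, preserve $j$, and commute with $\Phi$ and $\Theta$. As the $E_1$ page has no $h$-torsion, $w_\sigma$ is independent of $\sigma$.
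\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
The differentials $d_3$ and $d_5$ of the spectral sequence over $\F[h]$ commute with $\Phi$ and $\Theta$. By Lemma~\ref{lem:weight}, they lower the weight $w$ by $3$ and $6$. The first changes the parity of $w$, and the second that of $\binom w2$. Therefore $hd_3=0$ and $h^3d_5=0$, which finishes (c).

For (a), we will transfer the relations among $Q_0$, $Q_1$, and $\Sq^2$ to the Khovanov complex. Let $N$ and $N'$ act on the degree $t$ part of $M$ by $t$ and $\binom{t+1}{2}$, so that $[Q_1,N]=Q_1$ and $[Q_1,N']=Q_1N$. Let
\[\Lambda=\F[h,\eta]/(h^2,h\eta^3,\eta^4),\qquad\deg\eta=1.\]
By \eqref{eqn:milnor} and $\Sq^2\Sq^2=Q_0Q_1$, the degree 3 operator
\[Q_1+hQ_0+\eta\Sq^2+h\eta N+\eta^2Q_0N+\eta^3N'\]
on $M\otimes\Lambda$ squares to zero. It is a perturbation of the differential of $\bigoplus_\sigma(M_\sigma,Q_1)$ by terms which raise height or have nilpotent coefficients. Contract each $(M_\sigma,Q_1)$ onto its homology. The sum $C$ of these homologies is the reduced Khovanov complex, and the homological perturbation lemma gives a degree 3 differential
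\[\partial+h\beta+\eta\varphi+h\eta\kappa+\eta^2\lambda+h\eta^2\mu+\eta^3\omega\]
on $C\otimes\Lambda$ which does not lower height. Here $(C,\partial)$ is filtered homotopy equivalent to $(M,Q_1)$. Expanding the square gives $\partial^2=[\partial,\beta]=[\partial,\varphi]=0$ and
\begin{equation}\label{eqn:chain}
\begin{aligned}
{}[\beta,\varphi]&=[\partial,\kappa],&\qquad\varphi^2&=[\partial,\lambda],\\
[\beta,\lambda]+[\varphi,\kappa]&=[\partial,\mu],&[\varphi,\lambda]&=[\partial,\omega].
\end{aligned}
\end{equation}

Let a subscript denote the amount by which a component raises height. Since $\deg\equiv i$ modulo 2 on $C$, the maps $\partial,\beta,\lambda,\mu$ have only odd components, and $\varphi,\kappa,\omega$ only even ones. The component $\varphi_0$ is the action of $\Sq^2$ on the homologies $H(M_\sigma,Q_1)$. It vanishes, by Lemma~\ref{lem:weight} reduced modulo $h$. The lowest terms of the identities above now say that $\partial_3,\beta_1,\varphi_2,\kappa_0,\lambda_1,\omega_0$ commute with the Khovanov differential $\partial_1$.

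Let $d$ and $f$ be the maps on $\Khr(K)$ induced by $\partial_3$ and $\varphi_2$. They have the required degrees by \eqref{eqn:q}, and $d$ is the differential $d_3$ in (b). The map induced by $\beta_1$ is $b$, since $\partial_1+h\beta_1$ is the $E_1$ differential of $M[h]/(h^2)$. Keeping the names $\kappa_0,\lambda_1,\omega_0$ for the other induced maps, we read off from the next terms of our identities that $d$ commutes with $b$ and $f$, and that
\begin{equation}\label{eqn:homology}
[b,f]=[d,\kappa_0],\quad f^2=[d,\lambda_1],\quad[b,\lambda_1]=[f,\kappa_0],\quad[f,\lambda_1]=[d,\omega_0].
\end{equation}
These are the parts of \eqref{eqn:chain} of heights $3$, $4$, $2$, and $3$.

We now compute $\kappa_0$ and $\omega_0$, which preserve each resolution. Let $z\in M_\sigma$ be a $Q_1$-cycle of degree $t$. By parity and the vanishing of $\varphi_0$, we can solve
\[Q_1u=Q_0z,\qquad Q_1z_1=\Sq^2z,\qquad Q_1z_2=\Sq^2z_1+tQ_0z.\]
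Because the perturbed inclusion of $C\otimes\Lambda$ is a chain map, we have
\begin{align*}
\kappa_0[z]&=[Q_0z_1+\Sq^2u+tz],\\
\omega_0[z]&=[\Sq^2z_2+(t+1)Q_0z_1+N'z].
\end{align*}
Any solutions may be used here. Indeed, $u$ and $z_1$ are unique up to boundaries, by parity. Adding a boundary to $u$, or adding $Q_1m$ to $z_1$ and $\Sq^2m$ to $z_2$, changes both expressions by boundaries. So does adding a cycle to $z_2$, since $\varphi_0=0$.

Fix $k$, and write $c=c_k$ and $x=c^2$. The Cartan formula says that $x$ commutes with $Q_0$ and $Q_1$, and that
\[[Q_0,c]=x,\qquad[Q_1,c]=x^2,\qquad[\Sq^2,c]=xQ_0,\qquad[\Sq^2,x]=x^2.\]
For the cycle $xz$, we may therefore replace $(u,z_1,z_2)$ by
\[(xu,\ \ xz_1+cz,\ \ xz_2+cz_1+xu).\]
Substituting these, and discarding the boundaries $Q_1(cu)$ and $Q_1(cz_2+cu)$, yields
\[\kappa_0[xz]=x(\kappa_0+1)[z],\qquad\omega_0[xz]=x(\omega_0+\kappa_0)[z].\]
Both maps act on $v_\sigma$ by scalars, for degree reasons. Hence they act on the part of $H(M_\sigma,Q_1)$ in grading $j$ by scalars $\kappa_0(j)$ and $\omega_0(j)$, where these functions $\Z\to\F$ satisfy
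\[\kappa_0(j-1)=\kappa_0(j)+1,\qquad\omega_0(j-1)=\omega_0(j)+\kappa_0(j).\]
Such a pair of functions is determined by its values at a single $j$. Since $\kappa_0$ and $\omega_0$ commute with the edge maps, all of which are nonzero, the functions are the same for every $\sigma$. As $b,f,d$ raise $j$ by $1,2,3$, we conclude that
\[[b,\kappa_0]=b,\qquad[f,\kappa_0]=0,\qquad[d,\kappa_0]=d,\qquad[d,\omega_0]=d\kappa_0.\]

The first identity in \eqref{eqn:homology} now reads $bf+fb=d$. The last two, together with $b^2=0$, show that $\lambda_1+b\kappa_0$ commutes with $b$ and with $f$. It therefore commutes with $d$, and the remaining identity gives
\[f^2=[d,\lambda_1]=[d,b\kappa_0]=bd.\]
This proves Proposition~\ref{prop:structure}, and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
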